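\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{\bf Stable solitons of every degree in the pure $O(3)$ model on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $O(3)$ model on a flat two-torus is studied analytically, with no Skyrme or potential term. Its static lumps have been seen to shrink, and in degree one there are no static solutions at all. Solitons that move with velocity $v$ while rotating internally with frequency $\omega\ne0$ are shown to exist as ground states in every non-zero degree, one included, exactly when $\omega v/(1-|v|^2)$ is not in the dual lattice. The set of ground states of each degree is stable for all time, without any symmetry assumption on the perturbation. An explicit open set of degree-one data is found whose solutions stay smooth for ever and do not shrink.
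\end{abstract}

\section{Introduction}

The non-linear $O(3)$ model in (2+1) dimensions is one of the simplest relativistic field theories with topological solitons. It describes the long-wavelength dynamics of planar antiferromagnets, and its solutions are known to analysts as wave maps. Since the static energy is conformally invariant, nothing fixes the size of a static lump. In the plane, lumps can collapse in finite time \cite{KST,RS,RR}. The threshold theorem of Sterbenz and Tataru \cite{ST} excludes collapse for energies below $4\pi$, but every field of non-zero degree has energy at least $4\pi$.

The model on a torus was simulated by Cova and Zakrzewski \cite{CZ}. They found that its solitons shrink unless a Skyrme term is added. In degree one, where no static solution exists \cite{EW}, they built a lump out of a quasi-periodic quotient of $\sigma$-functions and saw it collapse. Later work is in keeping with this picture. Speight showed that the two-lump moduli space is geodesically incomplete \cite{Sp1}, and justified the geodesic approximation in degrees $\ge2$ for times of the order of the inverse velocity \cite{Sp2}. Rupflin and Woodward \cite{RW} quantified how close a degree-one map of nearly minimal energy is to a collapsed one. The closest positive results concern spherical domains, where Shatah and Tahvildar-Zadeh \cite{STZ} and Shahshahani \cite{Sh} obtained internally rotating solutions that are stable under \emph{equivariant} perturbations. We know of no earlier result on the torus that gives stability for all time in any non-zero degree.

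Here we prove that the Skyrme term is not needed. On every flat torus, and in every degree, the pure model has smooth solitons that move and rotate internally at the same time. They form a compact set, and any smooth data close to that set in the energy norm give a solution which is smooth, and stays close, for all time. In degree one the energy of these solitons can be arbitrarily near $4\pi$.

The mechanism is the relativity of simultaneity. In the rest frame of a moving soliton, identified points of the torus lie at different times, so an internal rotation turns the periodic boundary conditions into twisted ones. The twist can absorb the quasi-periodicity of the field used in \cite{CZ}, and it then fixes the size of the lump. Neither the motion nor the rotation produces a twist by itself.

Several of our tools are borrowed. The insertion of a small lump to get a strict energy inequality is due to Brezis and Coron \cite{BC} and Jost \cite{Jo}, and the passage from compactness to stability to Cazenave and Lions \cite{CL}. The twist acts like a Dzyaloshinskii--Moriya term, which was used to obtain magnetic skyrmions by Melcher \cite{Me}, in higher degree in \cite{MSS}, and with easy-plane anisotropy in \cite{DIL,BM}. For the Bogomolny identity in a background gauge field see \cite{Sc}, and for twisted instantons see \cite{Br}. Internal rotation is also what stabilizes the Q-lumps of Leese \cite{Le}, in a model with a potential.

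Section~\ref{sec:model} sets up the model in a moving frame, and section~\ref{sec:method} derives a criterion for global regularity (Theorem~\ref{th:global}). Explicit lumps of degree one are treated in section~\ref{sec:one} (Theorem~\ref{th:one}). The main result, on solitons of arbitrary degree, is Theorem~\ref{th:main} of section~\ref{sec:all}. Section~\ref{sec:end} contains some final comments.

\section{The $O(3)$ model on the torus}\label{sec:model}

Let $T_2=\R^2/\Lambda$ be a flat torus of area $A$. Its dual lattice is
$\Lambda^*=\{k: k\cdot\ell\in2\pi\Z \text{ for all }\ell\in\Lambda\}$,
and $\kappa$ denotes the length of the shortest non-zero vector of $\Lambda^*$. The field $\phi(t,x)$ takes values in the unit sphere $S_2\subset\R^3$. The Lagrangian density $\frac12\partial_\mu\phi\cdot\partial^\mu\phi$, which is twice that of \cite{CZ}, gives
\begin{equation}\label{eq:motion}
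\phi_{tt}-\nabla^2\phi+(|\phi_t|^2-|\nabla\phi|^2)\phi=0 .
\end{equation}
A \emph{state} is a pair $(\phi,\chi)\in H^1(T_2,S_2)\times L^2(T_2,\R^3)$ with $\phi\cdot\chi=0$, where $\chi$ stands for $\phi_t$. Distances between states are measured in $H^1\times L^2$. Smooth data determine a unique smooth solution on a maximal time interval \cite{SS}. It conserves the energy, momentum, isospin and degree,
\[
E=\frac12\int(|\chi|^2+|\nabla\phi|^2),\qquad P_j=-\int\chi\cdot\partial_j\phi,\qquad \vec J=\int\phi\times\chi,
\]
\[
Q=\frac1{4\pi}\int\phi\cdot(\partial_1\phi\times\partial_2\phi).
\]
Smooth maps are dense in $H^1(T_2,S_2)$ \cite{SU}. As $Q$ is continuous on this space, it is integer-valued and locally constant.

Put $e=(0,0,1)$, let $R(\vartheta)$ be the rotation through $\vartheta$ about $e$, and write $J=e\cdot\vec J$. Fix $\omega\in\R$ and $v\in\R^2$ with $|v|<1$, and set $\gamma=(1-|v|^2)^{-1/2}$. We take the $x_1$-axis along $v$. Our basic conserved quantity is
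\begin{equation}\label{eq:H}
H=E-v\cdot P-\omega J=\int\cE\,dx-\omega J ,
\end{equation}
where
\[
\cE=\tfrac12|\chi+v\cdot\nabla\phi|^2+\tfrac12\left(\gamma^{-2}|\partial_1\phi|^2+|\partial_2\phi|^2\right).
\]
Note that
\begin{equation}\label{eq:coercive}
\cE\ge\gamma^{-1}|\phi\cdot(\partial_1\phi\times\partial_2\phi)|,\qquad
H\ge(1-|v|)E-|\omega|\sqrt{2AE}.
\end{equation}
Let $h_d$ be the infimum of $H$ over the states of degree $d$. A state of degree $d$ with $H=h_d$ is called a \emph{ground state}.

With the antisymmetric operator $B\phi=\omega\,e\times\phi-v\cdot\nabla\phi$ we have
\begin{equation}\label{eq:square}
H=\frac12\int|\chi-B\phi|^2dx+\frac12\int\left(|\nabla\phi|^2-|B\phi|^2\right)dx .
\end{equation}
To simplify the last term we undo the Lorentz contraction. Put
\[
y=(\gamma x_1,x_2),\qquad z=y_1+iy_2,\qquad U(y)=\phi(x).
\]
Then $U$ is defined on a torus $\hat T=\R^2/\hat\Lambda$ of area $\hat A=\gamma A$, with dual lattice $\hat\Lambda^*=\{(k_1/\gamma,k_2):k\in\Lambda^*\}$. Define
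\[
\Omega=\gamma\omega,\qquad \alpha=\Omega v,\qquad D_jU=\partial_{y_j}U+\alpha_j\,e\times U .
\]
Using $|e\times U|^2=1-U_3^2$ and $\omega^2+|\alpha|^2=\Omega^2$, we find that the last term of (\ref{eq:square}) equals $F(U)/\gamma$, where
\begin{equation}\label{eq:F}
F(U)=\frac12\int_{\hat T}\left[\,|D_1U|^2+|D_2U|^2-\Omega^2(1-U_3^2)\right]dy .
\end{equation}
So $f_d=\gamma h_d$ is the infimum of $F$ in degree $d$, and the ground states are the pairs $(\phi,B\phi)$ for which $U$ attains $f_d$. The twist is measured by
\[
\rho={\rm dist}(\alpha,\hat\Lambda^*)\le|\alpha|\le|\Omega| .
\]
It vanishes exactly when $\gamma^2\omega v\in\Lambda^*$.

The least value of $F$ over all degrees can be computed. For $\psi=U_1+iU_2$, Fourier series give $\int|\nabla\psi+i\alpha\psi|^2\ge\rho^2\int|\psi|^2$. Since $1-U_3^2=|\psi|^2\le1$ and $\rho\le|\Omega|$, it follows that $F\ge\frac12(\rho^2-\Omega^2)\hat A$. Equality holds for the degree-zero map $\psi=e^{ik\cdot y}$, $U_3=0$, with $k\in\hat\Lambda^*$ and $|k+\alpha|=\rho$. Hence
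\begin{equation}\label{eq:f0}
f_0=\min_d f_d=\tfrac12(\rho^2-\Omega^2)\hat A .
\end{equation}
For $k\in\Lambda^*$ and $\hat k=(k_1/\gamma,k_2)$ we have $|\hat k+\alpha|^2-|\alpha|^2\ge|k|^2/\gamma^2-2|\omega||v||k|$. Therefore
\begin{equation}\label{eq:small}
2\gamma^2|\omega||v|\le\kappa\quad\Longrightarrow\quad\rho=|\alpha|,\quad h_0=-\tfrac12\omega^2A .
\end{equation}

Next comes the Bogomolny identity. The covariant Jacobian is
\[
U\cdot(D_1U\times D_2U)=U\cdot(\partial_1U\times\partial_2U)+\alpha_1\partial_2U_3-\alpha_2\partial_1U_3 ,
\]
and it integrates to $4\pi Q$. So, with $\beta_\pm(U)=\frac12|D_2U\mp U\times D_1U|^2$,
\begin{equation}\label{eq:bog}
F(U)=\pm4\pi Q(U)+\int\beta_\pm(U)-\frac{\Omega^2}2\int(1-U_3^2).
\end{equation}
The reflection $U_3\to-U_3$ preserves $F$, reverses $Q$ and exchanges $\beta_+$ with $\beta_-$.

On the covering plane the twist can be gauged away. The map $V=R(\alpha\cdot y)U$ satisfies $\partial_jV=R(\alpha\cdot y)D_jU$ and $V_3=U_3$. If $w$ is any positively oriented stereographic coordinate of $V$, then
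\begin{equation}\label{eq:beta}
\beta_+(U)=\frac{8|w_{\bar z}|^2}{(1+|w|^2)^2}.
\end{equation}

\section{Variational procedure for the time evolution}\label{sec:method}

We control the evolution through the conservation of $H$. For this we need to know what it costs to gain or lose a small lump.

\subsection{Gaining and losing a lump}

\begin{lemma}\label{lem:insert}
For all $d$ we have $f_{d\pm1}\le f_d+4\pi$. If $f_d$ is attained by a smooth map $U$ with $\beta_\pm(U)\not\equiv0$, then $f_{d\pm1}<f_d+4\pi$, with the same choice of sign.
\end{lemma}

\begin{proof}
By reflection it suffices to treat the upper sign. Let $U$ be smooth of degree $d$. Take any point of $\hat T$ as the origin, and choose the coordinate $w$ of $V$ so that $w(0)=0$. For a complex number $c\ne0$ and small $r>0$, replace $w$ in the disc $|z|<r$ by
\[
w_r=w+c\left(\frac{r^2}{z}-\bar z\right).
\]
The added term vanishes on $|z|=r$, and $1/w_r=z/(cr^2+zw-c|z|^2)$ is smooth near $z=0$. Undoing the gauge transformation, we get a Lipschitz map $U_r:\hat T\to S_2$.

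In the disc, $w$ omits the value $\infty$, whereas $w_r$ takes it once, with positive orientation. The integral of the covariant Jacobian therefore increases by $4\pi$, and $Q(U_r)=d+1$. Moreover $|U_r-U|\le2|w_r-w|\le2|c|r^2/|z|$, so the last term of (\ref{eq:bog}) changes by $O(r^3)$. By (\ref{eq:bog}) and (\ref{eq:beta}),
\[
F(U_r)=F(U)+4\pi+8\int_{|z|<r}\left[\frac{|w_{\bar z}-c|^2}{(1+|w_r|^2)^2}-\frac{|w_{\bar z}|^2}{(1+|w|^2)^2}\right]dy+O(r^3).
\]
For any $c$ the integral is $O(r^2)$. As smooth maps are dense, this proves the first claim.

For the second, put the origin where $\beta_+\ne0$ and take $c=w_{\bar z}(0)$. Then $w_{\bar z}-c=O(r)$ in the disc, and
\[
F(U_r)=F(U)+4\pi-8\pi|c|^2r^2+O(r^3). \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:weak}
If maps $U_n$ of degree $d$ converge weakly in $H^1$ to $U$, then
\[
\liminf F(U_n)\ge F(U)+4\pi|d-Q(U)| .
\]
\end{lemma}

\begin{proof}
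The maps $U_n$ are uniformly bounded and converge in $L^2$. Hence the last term of (\ref{eq:bog}) converges, and $D_2U_n\mp U_n\times D_1U_n$ converges weakly in $L^2$ to $D_2U\mp U\times D_1U$. Thus
$\liminf F(U_n)\mp4\pi d\ge F(U)\mp4\pi Q(U)$
for both signs.
\end{proof}

\subsection{Global regularity}

We use the following result of Sterbenz and Tataru (\cite{ST}, Theorems 1.2 and 1.3 and sections 1.1 and 2). It concerns a single light cone, so it applies on the torus after lifting to the plane.

\begin{quote}
\emph{If a smooth solution of (\ref{eq:motion}) cannot be continued past a finite time $T$, there are $t_n\to T$, points $x_n$ and scales $r_n\to0$ such that $\phi(t_n+r_nt,x_n+r_nx)$ converges in $H^1_{\rm loc}([-\frac12,\frac12]\times\R^2)$ to a Lorentz transform $\Phi$ of a non-constant harmonic map $\R^2\to S_2$ of finite energy.}
\end{quote}

Define the threshold
\begin{equation}\label{eq:threshold}
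h_d^*=\min(h_{d-1},h_d,h_{d+1})+4\pi/\gamma .
\end{equation}
By (\ref{eq:f0}) we have $h_d^*\ge h_0+4\pi/\gamma$, with equality for $|d|\le1$.

\begin{theorem}\label{th:global}
Smooth data of degree $d$ with $H<h_d^*$ give a solution of (\ref{eq:motion}) that is smooth for all $t\in\R$. Moreover, there are $r>0$ and $\mu<4\pi/\gamma$ such that, at all times,
\begin{equation}\label{eq:noconc}
\int_{|x-x_0|<r}\cE\,dx\le\mu\qquad\text{for every }x_0\in T_2 .
\end{equation}
\end{theorem}

By (\ref{eq:coercive}) this says that no disc of radius $r$ ever holds a full unit of topological charge. Collapse is thus excluded even as $t\to\infty$.

\begin{proof}
Fix $h<h_d^*$. We first show that, for suitable $r$ and $\mu$, (\ref{eq:noconc}) holds for \emph{all} states of degree $d$ with $H\le h$. If not, then after translations there are such states $(\phi_n,\chi_n)$ and radii $r_n\to0$ with
\[
\liminf\int_{|x|<r_n}\cE_n\,dx\ge4\pi/\gamma .
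\]
By (\ref{eq:coercive}) their energies are bounded. A subsequence converges weakly to a state $(\phi,\chi)$, of degree $d'$ say, and $\phi_n\to\phi$ in $L^2$.

Suppose $d'\ne d$. Then (\ref{eq:square}), Lemma~\ref{lem:weak} and repeated use of Lemma~\ref{lem:insert} give
\[
h\ge h_{d'}+4\pi|d-d'|/\gamma\ge h_{d\pm1}+4\pi/\gamma\ge h_d^*,
\]
where the sign is that of $d'-d$.

Suppose $d'=d$. The isospins $J_n$ converge to $J$. Also $\cE$ is a non-negative quadratic form in $(\chi,\nabla\phi)$, so its integral over $\{|x|>r'\}$ is weakly lower semicontinuous. Hence, for each small $r'>0$,
\[
h\ge4\pi/\gamma+\int_{|x|>r'}\cE\,dx-\omega J .
\]
Letting $r'\to0$ gives $h\ge4\pi/\gamma+h_d\ge h_d^*$. Both cases contradict $h<h_d^*$.

Since $H$ and $Q$ are conserved, (\ref{eq:noconc}) holds for as long as the solution exists. Suppose that it breaks down at a finite time, and let $\Phi$ be the limit quoted above. A harmonic map $\R^2\to S_2$ of finite energy is a rational function of $x_1\pm ix_2$. Each time slice of $\Phi$ is a non-constant such map composed with an invertible affine map, so the modulus of its Jacobian has integral at least $4\pi$. By (\ref{eq:coercive}) there is then a radius $K$ with
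\[
\int_{-1/2}^{1/2}\int_{|x|<K}\cE(\Phi)\,dx\,dt>\mu .
\]
The same inequality holds for the rescaled solutions when $n$ is large. By scale invariance, at some time the disc $|x-x_n|<Kr_n$ carries more than $\mu$. As $Kr_n\to0$, this contradicts (\ref{eq:noconc}).
\end{proof}

One consequence can be phrased in terms of the conserved quantities alone.

\begin{corollary}
Smooth data give a global smooth solution whenever
\[
E<\sqrt{16\pi^2+|P|^2}+\frac{|\vec J|^2}{2A}\qquad\text{and}\qquad
|\vec J|\,|P|\sqrt{16\pi^2+|P|^2}\le8\pi^2\kappa A .
\]
\end{corollary}

\begin{proof}
Rotate the target so that $\vec J=Je$. Take $\omega=J/A$ and $v=P/\sqrt{16\pi^2+|P|^2}$. The second condition is then the hypothesis of (\ref{eq:small}), and the first reads $H<h_0+4\pi/\gamma$.
\end{proof}

\section{Solitons of degree one}\label{sec:one}

Throughout this section we assume
\begin{equation}\label{eq:range}
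0<2\gamma^2|\omega||v|\le\kappa .
\end{equation}
Then $\rho=|\alpha|>0$ and $h_1^*=4\pi/\gamma-\frac12\omega^2A$. Vectors of the $y$-plane are identified with complex numbers.

\subsection{The initial field}

The Weierstrass function of the lattice $\hat\Lambda$ obeys
\[
\sigma(z+\ell)=\pm e^{\eta(\ell)(z+\ell/2)}\sigma(z),\qquad \ell\in\hat\Lambda .
\]
Here $\eta$ extends to a real-linear function, and by Legendre's relation $\eta(z)=c_0z+\pi\bar z/\hat A$ for a constant $c_0$. The quotient $\sigma(z-a)/\sigma(z-b)$ used in \cite{CZ} is thus multiplied by $e^{(b-a)\eta(\ell)}$ under $z\to z+\ell$. We remove this multiplier by a smooth factor, and tie $\delta=b-a$ to the twist:
\begin{equation}\label{eq:W}
W=e^{-\delta\eta(z)}\,\frac{\sigma(z+\delta/2)}{\sigma(z-\delta/2)},\qquad
\delta=\frac{i\alpha\hat A}{2\pi},\qquad |\delta|=\frac{\gamma^2|\omega||v|A}{2\pi}.
\end{equation}
The function $W$ is periodic. Because $\hat\Lambda^*=(2\pi i/\hat A)\hat\Lambda$ and $\rho>0$, its zero and its pole are distinct points of $\hat T$. So $W=(U_1+iU_2)/(1+U_3)$ defines a smooth map $U^\circ$ of degree one. Let $\phi^\circ(x)=U^\circ(y)$.

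Since $\alpha\cdot y=\frac12(\bar\alpha z+\alpha\bar z)$, the terms in $\bar z$ cancel in the exponent of $e^{i\alpha\cdot y}W$. This function is therefore meromorphic, and $\beta_+(U^\circ)\equiv0$ by (\ref{eq:beta}). Then (\ref{eq:bog}) gives
\begin{equation}\label{eq:FW}
F(U^\circ)=4\pi-\tfrac12\Omega^2\hat A\,(1-m),\qquad m=\frac1{\hat A}\int(U^\circ_3)^2dy .
\end{equation}

To estimate $m$, let $\Gamma(z)=\ln|\sigma(z)|-\frac12{\rm Re}\,[z\eta(z)]$. From ${\rm Re}\,[z\eta(z')]={\rm Re}\,[z'\eta(z)]$ it follows that $\Gamma$ is periodic and that
\[
\ln|W|=\Gamma(z+\delta/2)-\Gamma(z-\delta/2).
\]
The Laplacian of $\Gamma$ is a point mass $2\pi$ at the origin minus the constant $2\pi/\hat A$. Its Fourier coefficients for $k\ne0$ are thus $-2\pi/(\hat A|k|^2)$. Now $|U_3^\circ|=|\tanh\ln|W||\le|\ln|W||$, so Parseval's identity yields
\begin{equation}\label{eq:m}
m\le\frac{16\pi^2}{\hat A^2}\sum_{k\in\hat\Lambda^*\setminus\{0\}}\frac{\sin^2(k\cdot\delta/2)}{|k|^4}.
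\end{equation}
Splitting the sum at $|k|=1/|\delta|$ shows that, for fixed $v$,
\begin{equation}\label{eq:mlog}
m=O(\omega^2\ln|\omega|^{-1})\qquad\text{as }\omega\to0 .
\end{equation}

The bound can be made explicit on the square torus of side $L$, with $v$ parallel to a side. Condition (\ref{eq:range}) then reads $0<|\delta|\le L/2$, and $k=(2\pi/L)(j/\gamma,n)$ with $j,n\in\Z$. Put $\xi=\pi|\delta|/L$ and assume $\xi\le1$. Comparison with integrals gives
\[
\sum_{j\in\Z}\frac1{(j^2/\gamma^2+n^2)^2}\le\frac{\gamma(1+\pi/2)}{|n|^3}\quad(n\ne0),\qquad
\sum_{n\ge1}\frac{\sin^2n\xi}{n^3}\le\xi^2\left(\frac52+\ln\frac1\xi\right),
\]
where the second sum is split at $n=1/\xi$. Inserting these in (\ref{eq:m}), we obtain
\begin{equation}\label{eq:msquare}
m\le(2+\pi)\frac{|\delta|^2}{L^2}\left(\frac52+\ln\frac L{\pi|\delta|}\right).
\end{equation}

\subsection{Time evolution}

To follow the size and orientation of the lump we introduce
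\[
M_j=\int_{\hat T}(e\times U)\cdot\partial_jU\,dy,\qquad s=\frac{M_1+iM_2}{2\pi i}.
\]
We shall see that $s=(1-m)\delta$ for $U^\circ$, so $s$ measures the separation between the zero and the pole. For every constant vector $p$ we have $2\pi|s|\le\|U-p\|_{L^2}\|\nabla U\|_{L^2}$. Hence $s\to0$ for any lump of bounded energy that shrinks to a point on a constant background.

By (\ref{eq:square}) and (\ref{eq:bog}), every state of degree one has $H\ge4\pi/\gamma-\frac12\gamma^2\omega^2A$. We may therefore define a conserved number $\epsilon\ge0$ by
\begin{equation}\label{eq:eps}
H=\frac{4\pi}\gamma-\frac12\gamma^2\omega^2A\,\bigl(1-\epsilon^2|v|^2\bigr).
\end{equation}

\begin{theorem}\label{th:one}
Assume (\ref{eq:range}). All smooth data of degree one with $\epsilon<1$ give solutions that are smooth for all time and satisfy
\begin{equation}\label{eq:size}
|s(t)-\delta|\le\epsilon|\delta|\qquad\text{for all }t\in\R .
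\end{equation}
The data $(\phi^\circ,B\phi^\circ)$ have $\epsilon^2=m/|v|^2$. When $m<|v|^2$, the conclusion thus holds for these data and for all smooth data in a neighbourhood of them. This is the case for every $v\ne0$ if $\omega\ne0$ is small enough.
\end{theorem}

\begin{proof}
The condition $\epsilon<1$ is the same as $H<h_1^*$, so Theorem~\ref{th:global} gives global regularity. The value of $\epsilon$ for the explicit data follows from (\ref{eq:square}) and (\ref{eq:FW}), and the last claim from (\ref{eq:mlog}).

For (\ref{eq:size}), let $U$ have degree one and put $N=\frac12\int|\nabla U|^2-4\pi$ and $I=\int(1-U_3^2)\le\hat A$. The Bogomolny bound $\frac12\int|DU|^2\ge4\pi$ holds with any $\alpha'\in\R^2$ in place of $\alpha$. It reads
\begin{equation}\label{eq:allalpha}
N+\alpha'\cdot M+\tfrac12|\alpha'|^2I\ge0 .
\end{equation}
For $U^\circ$ the left side vanishes at $\alpha'=\alpha$. This forces $M=-I\alpha$, that is, $s=(1-m)\delta$, as announced. For general $U$, the choice $\alpha'=-M/\hat A$ gives $N\ge|M|^2/(2\hat A)$. Using also $|\alpha|\le|\Omega|$, we get
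\begin{align*}
F-4\pi+\tfrac12\Omega^2\hat A&=N+\alpha\cdot M+\tfrac12|\alpha|^2I+\tfrac12\Omega^2(\hat A-I)\\
&\ge\frac{|M|^2}{2\hat A}+\alpha\cdot M+\tfrac12|\alpha|^2\hat A=\frac{|M+\hat A\alpha|^2}{2\hat A}.
\end{align*}
Since $F\le\gamma H$, (\ref{eq:eps}) shows that the left side is at most $\frac12\epsilon^2|\alpha|^2\hat A$. Finally, $|M+\hat A\alpha|=2\pi|s-\delta|$ and $\hat A|\alpha|=2\pi|\delta|$.
\end{proof}

As an example, take the square torus with $L=4$, on which a lump with $|b-a|\approx0.51$ was seen to collapse in \cite{CZ}. Choose $v=(3/5,0)$ and $\omega=\pi/15$, so that $|\delta|=1/2$. Then (\ref{eq:msquare}) gives $m<0.28$, whereas $|v|^2=0.36$. This lump, of nearly the same size, never collapses, and neither does any small smooth perturbation of it.

\section{Solitons of arbitrary degree}\label{sec:all}

The lumps of the last section need not keep their shape exactly. We now obtain exact solitons, with no smallness condition on $v$ or $\omega$. Let $\mathcal G_d$ be the set of ground states of degree $d$.

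\begin{theorem}\label{th:main}
Let $T_2$ be any flat torus, $|v|<1$ and $\omega\ne0$. If
\begin{equation}\label{eq:nonres}
\frac{\omega v}{1-|v|^2}\notin\Lambda^*,
\end{equation}
then the following hold for every $d\in\Z$.
\begin{enumerate}
\item[(a)] The set $\mathcal G_d$ is non-empty and compact. Each of its elements $(\phi_0,B\phi_0)$ is smooth, and
\begin{equation}\label{eq:soliton}
\phi(t,x)=R(\omega t)\,\phi_0(x-vt)
\end{equation}
solves (\ref{eq:motion}).
\item[(b)] For every $\zeta>0$ there is a $\zeta'>0$ such that all smooth data within distance $\zeta'$ of $\mathcal G_d$ give solutions that are smooth, and within distance $\zeta$ of $\mathcal G_d$, for all $t\in\R$.
\end{enumerate}
If (\ref{eq:nonres}) fails, then $\mathcal G_d$ is empty for every $d\ne0$.
\end{theorem}

Recall that (\ref{eq:nonres}) means $\rho>0$. We assume it until the last paragraph of subsection~\ref{sub:exist}.

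\subsection{Existence}\label{sub:exist}

\emph{Minimizers are smooth and give solutions.} Let $U$ attain $f_d$. The degree is locally constant in $H^1$, so $U$ is a critical point of $F$. Thus $V=R(\alpha\cdot y)U$ is a weak solution of
\begin{equation}\label{eq:EL}
\nabla^2V+|\nabla V|^2V=\Omega^2V_3\,(e-V_3V).
\end{equation}
The right side is bounded, and $|\nabla V|^2V_i=\sum_j(V_i\nabla V_j-V_j\nabla V_i)\cdot\nabla V_j$. We use Theorem 1.1 of Sharp and Topping \cite{ShT}: in two dimensions, an $H^1$ solution of $-\nabla^2V=\mathcal A\cdot\nabla V+g$, with $\mathcal A\in L^2$ antisymmetric and $g\in L^p$, $1<p<2$, lies in $W^{2,p}_{\rm loc}$. So $\nabla V\in L^q_{\rm loc}$ for all $q<\infty$, and linear elliptic theory shows that $V$ is smooth.

In the original coordinates, the first variation of (\ref{eq:square}) says that $B^2\phi_0-\nabla^2\phi_0$ is parallel to $\phi_0$. The field (\ref{eq:soliton}) has $\phi_t=B\phi$ and $\phi_{tt}=B^2\phi$. Hence $\phi_{tt}-\nabla^2\phi$ is parallel to $\phi$, which is equivalent to (\ref{eq:motion}).

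\medskip
\emph{Minimizers never solve a Bogomolny equation.} Suppose that $U$ attains $f_d$ and that $\beta_+\equiv0$ or $\beta_-\equiv0$. Then $V$ is holomorphic or antiholomorphic, hence harmonic. By (\ref{eq:EL}) and $\Omega\ne0$ we get $U_3(1-U_3^2)\equiv0$, which leaves two cases.

If $U\equiv\pm e$, then $d=0$ and $F(U)=0$. But $f_0<0$ by (\ref{eq:f0}), because $\rho\le|\alpha|<|\Omega|$.

If $U_3\equiv0$, then $D_1U$ and $D_2U$ are both tangent to the equator, and $D_2U=\pm U\times D_1U$ forces both to vanish. Then $U_1+iU_2$ is a non-zero multiple of $e^{-i\alpha\cdot y}$, which is not periodic because $\rho>0$.

Both cases are impossible, so Lemma~\ref{lem:insert} gives
\begin{equation}\label{eq:strict}
f_{d+1}<f_d+4\pi\quad\text{and}\quad f_{d-1}<f_d+4\pi\qquad\text{whenever $f_d$ is attained.}
\end{equation}

\medskip
\emph{Minimizing sequences are compact.} Let $U_n$ have degree $d$ and $F(U_n)\to f_d$. The sequence is bounded in $H^1$, so a subsequence converges weakly to a map $U$, of degree $d'$ say. By Lemmas~\ref{lem:weak} and \ref{lem:insert},
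\[
f_d\ge F(U)+4\pi|d-d'|\ge f_{d'}+4\pi|d-d'|\ge f_d .
\]
Equality holds throughout, and so $U$ attains $f_{d'}$.

Suppose $d'\ne d$. Go from $d'$ to $d$ in unit steps, using (\ref{eq:strict}) for the first step and Lemma~\ref{lem:insert} for the others. This gives $f_d<f_{d'}+4\pi|d-d'|$, a contradiction. Hence $d'=d$ and $F(U_n)\to F(U)$. It follows that $\|DU_n\|_{L^2}\to\|DU\|_{L^2}$, so the convergence is strong in $H^1$. This proves (a).

\medskip
\emph{The untwisted case.} If $\rho=0$, then (\ref{eq:f0}) and Lemma~\ref{lem:insert} give $f_d\le4\pi|d|-\frac12\Omega^2\hat A$. By (\ref{eq:bog}), a map attaining $f_d$ must have $U_3\equiv0$. Its Jacobian then vanishes, so $d=0$. This proves the last assertion of the theorem.

\subsection{Stability}

All the $f_d$ are now known to be attained. Applying (\ref{eq:strict}) in degrees $d\pm1$, we get $h_d<h_{d\pm1}+4\pi/\gamma$, and therefore
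\[
h_d<h_d^* .
\]
The functions $H$ and $Q$ are continuous and $\mathcal G_d$ is compact. So data close enough to $\mathcal G_d$ have degree $d$ and $H<h_d^*$. By Theorem~\ref{th:global} their solutions are smooth for all time.

If (b) were false, there would be solutions $\phi_n$ whose data approach $\mathcal G_d$, and times $t_n$ at which their states are at distance at least $\zeta$ from $\mathcal G_d$. By the conservation laws these states have degree $d$ and $H\to h_d$. By (\ref{eq:square}), the corresponding maps $U_n$ form a minimizing sequence for $F$, and $\partial_t\phi_n-B\phi_n\to0$ in $L^2$ at the times $t_n$. The compactness just proved makes a subsequence of the states converge to a point of $\mathcal G_d$. This contradiction completes the proof of Theorem~\ref{th:main}. \qed

\medskip
In degree one we can also read off the size of the soliton. A ground state has $H$ no larger than that of $(\phi^\circ,B\phi^\circ)$, so it has $\epsilon^2\le m/|v|^2$. By (\ref{eq:mlog}), (\ref{eq:eps}) and (\ref{eq:size}), for fixed $v\ne0$ and $\omega\to0$,
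\begin{align*}
h_1&=\frac{4\pi}\gamma-\frac12\gamma^2\omega^2A+O\bigl(\omega^4\ln|\omega|^{-1}\bigr),\\
|s|&=\frac{\gamma^2|\omega||v|A}{2\pi}\left[1+O\Bigl(|\omega|\sqrt{\ln|\omega|^{-1}}\Bigr)\right].
\end{align*}
Finally, $h_1<h_0+4\pi/\gamma<4\pi$. With (\ref{eq:coercive}) this shows that the energy of the degree-one solitons tends to $4\pi$ when $v$ and $\omega$ both tend to zero through non-zero values. So there are open sets of global, non-shrinking solutions of degree one with energy arbitrarily close to the Bogomolny bound.

\section{Concluding remarks}\label{sec:end}

We have shown that the pure $O(3)$ model on any flat torus has solitons of every degree which are stable for all time against arbitrary small smooth perturbations. They are held up by the conserved momentum and isospin, and no term is added to the Lagrangian. For $\omega\ne0$, condition (\ref{eq:nonres}) is necessary and sufficient for ground states of non-zero degree to exist.

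In degree one, the rule that forbids a static solution becomes a formula for the size. An elliptic function with one zero $a$ and one pole $b$ would need $a=b$. With the twist, the separation must instead be $\gamma^2|\omega||v|A/2\pi$, at right angles to the motion, and the dynamics preserves this value in the sense of (\ref{eq:size}). There is no conflict with the collapse observed in \cite{CZ}, where the single lump was neither boosted nor set rotating.

Two limitations should be noted. The stability in Theorem~\ref{th:main} is that of the compact set $\mathcal G_d$, and we have not shown that this set is a single orbit of the translations and internal rotations. Also, Theorem~\ref{th:global} says nothing about data with $H\ge h_d^*$, and we do not know whether finite-time collapse occurs immediately above this threshold.

\end{document}
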